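\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sev}{Sev}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb{C}}}\def\PP{{\mathbb{P}}}\def\QQ{{\mathbb{Q}}}\def\ZZ{{\mathbb{Z}}}
\def\cD{{\mathcal{D}}}\def\cE{{\mathcal{E}}}\def\cF{{\mathcal{F}}}\def\cH{{\mathcal{H}}}
\def\cI{{\mathcal{I}}}\def\cK{{\mathcal{K}}}\def\cL{{\mathcal{L}}}\def\cM{{\mathcal{M}}}
\def\cN{{\mathcal{N}}}\def\cO{{\mathcal{O}}}\def\cP{{\mathcal{P}}}\def\cS{{\mathcal{S}}}
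\def\cT{{\mathcal{T}}}\def\cV{{\mathcal{V}}}\def\cX{{\mathcal{X}}}\def\cZ{{\mathcal{Z}}}

\title{HyperK\"ahler manifolds of degree two and Severi varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a general hyperK\"ahler manifold of $K3^{[n]}$-type with a polarization of Beauville-Bogomolov degree two is birational to a double cover of a component of a Severi variety. This component parametrizes hyperplane sections, with $n(n-1)$ nodes, of a hyperK\"ahler fourfold, and the double cover is the choice of a projective small resolution. The result holds in every dimension and for both divisibilities, leaving aside only the Lehn-Lehn-Sorger-van Straten eightfolds. For $n=2$ it is the projective duality of EPW sextics. For $n=3$ it describes the projective model in $\PP^9$ through the polar map of a Coble type quartic. Starting from the Debarre-Voisin and Iliev-Ranestad fourfolds, it gives birational models for locally complete families in dimensions $24$ and $40$.
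\end{abstract}

\maketitle

\section{Introduction}

On a K3 surface $S\subset\PP^{n+1}$ of degree $2n$, the span of $n$ general points contains $n$ further points. This defines Beauville's birational involution of $S^{[n]}$ \cite{beauville}. O'Grady observed that it deforms to a regular involution of a general manifold $X$ of $K3^{[n]}$-type with a polarization $H$ of Beauville-Bogomolov degree two, and he began the study of the map
$$\phi_H:X\dashrightarrow Y\subset |H|^\vee\simeq\PP^{\frac{n(n+3)}{2}}$$
and of its image $Y$ \cite{og-inv}. For $n=2$ he proved that $Y$ is an EPW sextic, whose projective dual is another EPW sextic \cite{og-epw,og-dual}.

Much less is known for $n\ge 3$. Beri and Manivel \cite{bm} studied the codimension one family of Hilbert schemes $S^{[n]}$ with $S$ of degree $8n-6$, and showed that $\phi_H$ has degree two there. They raised the problem of understanding the projective models that occur in their work, and asked in particular whether a certain sixfold in $\PP^9$ can be described through Lagrangian bundles.

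Here we describe $Y$ for the general member of the locally complete families, in all dimensions. The property of EPW sextics that extends to higher dimensions is their projective duality.

Let $n\ge 2$. We denote by $\cM_n^\gamma$ the moduli space of manifolds $(X,H)$ of $K3^{[n]}$-type with a polarization of degree $2$ and divisibility $\gamma$, and by $\cN_n^\gamma$ that of fourfolds $(Z,L)$ of $K3^{[2]}$-type with a primitive polarization of degree $2n-2$ and divisibility $\gamma$. These spaces are non-empty exactly when $\gamma=1$, or $\gamma=2$ and $4\mid n$. They are then irreducible of dimension $20$ \cite{apostolov,debarre}. We write $\Sev_\nu(Z,L)\subset |L|$ for the Severi variety of divisors whose singularities are exactly $\nu$ nodes. A set of $2k$ points $[v_i]$ spanning $\PP^{k-1}$ is \emph{self-associated} if $\sum\lambda_iv_i^2=0$ for some scalars $\lambda_i$, all nonzero.

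\begin{theorem}\label{main}
Suppose $(n,\gamma)\ne(4,2)$. To a general $(X,H)\in\cM_n^\gamma$ corresponds a general $(Z,L)\in\cN_n^\gamma$, and conversely, with an integral Hodge isometry $L^\perp\simeq H^\perp$ and an isomorphism $|H|^\vee\simeq|L|$ such that the following hold.
\begin{enumerate}
\item The variety $Y=\overline{\phi_H(X)}$ is the closure of an irreducible component of $\Sev_{n(n-1)}(Z,L)$. This component is generically reduced.
\item For a general $\Theta\in Y$, the images in $|L|^\vee$ of the nodes of $\Theta$ span a $\PP^{\binom n2-1}$, in which they are self-associated. The threefold $\Theta$ has exactly two projective small resolutions.
\item The map $\phi_H$ has degree two. Over $Y$, the manifold $X$ is birational to the variety of pairs made of a general $\Theta\in Y$ and a projective small resolution of $\Theta$.
\end{enumerate}
\end{theorem}

The codimension of $Y$ in $|L|$ is $\binom n2$, half of the number of nodes. Indeed half of the nodes force the other half (Proposition \ref{porism}). For $n=2$, a hyperplane tangent to an EPW sextic pulls back to a divisor with two nodes on the double cover, and we recover O'Grady's duality. The excluded case already has a geometric description: there $Z$ is the variety of lines of a cubic fourfold, and $X$ is the eightfold of \cite{llsvs}.

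Theorem \ref{main} turns a construction of fourfolds into a construction in higher dimension. The general members of $\cN_{12}^2$ and $\cN_{20}^2$ are described in \cite{dv} and \cite{ir}, see also \cite{debarre}.

\begin{coro}
Let $Z$ be the Debarre-Voisin fourfold of a general trivector in ten variables, with its Pl\"ucker polarization $L$. Then $\Sev_{132}(Z,L)$ has a component whose double cover by projective small resolutions is birational to a hyperK\"ahler manifold of dimension $24$. These manifolds form a locally complete family. The same holds in dimension $40$, for divisors with $380$ nodes on the variety of sums of powers of a general cubic fourfold.
\end{coro}

For $n=3$ we can be more concrete. Piroddi, R\'ios Ortiz, Rojas and Song proved that a general $(Z,L)\in\cN_3^1$ embeds in $\PP^9$ as the singular scheme of a unique quartic $(g=0)$ \cite[Theorem A]{prrs}.

\begin{theorem}\label{sixfold}
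For $n=3$, the six nodes of a general $\Theta\in Y$ lie on a smooth conic, and the polar map $dg:\PP^9\dashrightarrow|L|$ contracts this conic to the point $\Theta$. In this way $Y$ is birational to an irreducible component of the variety of six-secant conics to $Z$.
\end{theorem}

We also check that for $n\ge 3$ the variety $Y$ is never a transverse Lagrangian degeneracy locus of the kind that defines EPW sextics (Proposition \ref{noEPW}). Our results have two limitations. They concern general members, so they do not settle the conjecture of \cite{bm} about special moduli spaces of sheaves. And we do not decide whether the Severi varieties have other components.

\medskip
Several ingredients are known. The lattice theoretic correspondence between $\cM_n^\gamma$ and $\cN_n^\gamma$ is due to Apostolov \cite{apostolov}. On Hilbert schemes, the isomorphism $|H|^\vee\simeq|L|$ is the simplest case of strange duality \cite{og-inv,mo}. For $\gamma=1$, the fact that $\phi_H$ has degree two is part of O'Grady's L Conjecture \cite{og-inv}, and it follows by semicontinuity from \cite{bm}, at least for $n\le 200$. The idea of deforming objects of a K3 surface through their transforms on a Hilbert scheme comes from Markman and Mehrotra \cite{mm}, see also \cite{rz}; we rely on Addington's computation of their Ext groups \cite{addington}. What is new here is the identification with a Severi variety, and the geometry of the nodes.

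\medskip
The paper is organized as follows. Section 2 deals with Beauville's example, where $X=S^{[n]}$ parametrizes complexes on $Z=S^{[2]}$, the general one being supported on a threefold with $\binom{2n}{2}$ nodes. In section 3 we deform these complexes along all the polarized deformations of $Z$. In section 4 we show that exactly $n(n-1)$ nodes survive, and we deduce Theorem \ref{main}. The last section discusses sixfolds and Lagrangian bundles.

\section{The pencils}

\subsection{Two Hilbert schemes}
We work over $\CC$ and fix $(n,\gamma)$ as in Theorem \ref{main}. Let $S$ be a K3 surface of Picard rank one, with an ample class $\cH$ of square $2n$ equal to $\gamma$ times a generator. Since $(n,\gamma)\ne(4,2)$, the generator has square at least four, so $\cH$ is very ample \cite{saintdonat}. The space $V=H^0(S,\cH)$ has dimension $n+2$.

For $h\in H^2(S)$ we denote by $h_k$ the induced class on $S^{[k]}$. Let $2\delta$ and $2\delta'$ be the classes of the divisors of non-reduced schemes in $S^{[2]}$ and $S^{[n]}$. We set
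$$Z_0=S^{[2]},\quad L=\cH_2-\delta,\qquad X_0=S^{[n]},\quad H=\cH_n-\delta'.$$
For the Beauville-Bogomolov form $q$ we have $q(L)=2n-2$ and $q(H)=2$, and both classes have divisibility $\gamma$. They are the determinants of the tautological bundles $\cH^{[2]}$ and $\cH^{[n]}$, and by \cite[section 5]{egl}
$$H^0(Z_0,L)=\wedge^2V,\qquad H^0(X_0,H)=\wedge^nV.$$
As $S$ contains no line, $Z_0\to G(2,V^\vee)$ is finite, so $L$ is ample. We will not need any positivity for $H$.

The evaluation map
\begin{equation}\label{eval}
V\otimes\cO_{X_0\times Z_0}\longrightarrow \cH^{[n]}\boxplus\cH^{[2]}
\end{equation}
is a map between bundles of rank $n+2$. Its determinant is the image of $\wedge^{n+2}V$ in $\wedge^nV\otimes\wedge^2V$, a non-degenerate tensor. We denote its zero locus by $\Theta_0$.

\subsection{The nodes}
Let $G^\circ\subset G(2,V)$ be the open set of pencils $K$ with the following properties: each member is smooth or has a single node, the base locus consists of $2n$ simple points, and any $n$ of these are linearly independent. By the existence of Lefschetz pencils and the uniform position theorem \cite[III.1]{acgh}, $G^\circ$ is non-empty and the monodromy group of the base locus is the full symmetric group.

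Let $U\subset S^{[n]}$ be the open set of schemes $W$ such that $K_W=H^0(\cI_W\otimes\cH)$ is a pencil in $G^\circ$. The map $U\to G^\circ$ is \'etale. For $W\in U$ we write the base locus of $K_W$ as $W\sqcup W'$, so that $W\mapsto W'$ is Beauville's involution. The fiber of $\Theta_0$ over $W$ is the divisor
$$\Theta_W=\Theta_{W'}=\{\zeta\in S^{[2]}\;|\;\zeta\subset C\text{ for some curve }C\text{ of the pencil}\},$$
with equation $\wedge^2K_W\subset\wedge^2V$.

\begin{lemma}\label{nodes}
For $W\in U$, the singular points of $\Theta_W$ are the $\binom{2n}{2}$ pairs of distinct base points, and they are nodes.
\end{lemma}

\begin{proof}
Let $p,p'$ be distinct base points. After trivializing $\cH$, a basis of $K_W$ gives local coordinates $(a_1,a_2)$ at $p$ and $(b_1,b_2)$ at $p'$. Near $\{p,p'\}$ the equation of $\Theta_W$ is $a_1b_2-a_2b_1=0$, which is a node.

At the other points of $\Theta_W$ the map $K_W\otimes\cO\to\cH^{[2]}$ has corank one. So $\Theta_W$ is isomorphic there to the relative Hilbert scheme of pairs $(\zeta,C)$, and we check that the latter is smooth. This is clear if $C$ is smooth along $\zeta$. If $\zeta$ is reduced, we locally have the fiber product of two smooth surfaces over $\PP^1$, at least one of which is smooth over $\PP^1$. Finally let $\zeta$ be supported at the node of $C$, where the pencil is $xy=t$. Up to exchanging $x$ and $y$, the nearby schemes have ideals $(y-ax-b,\,x^2+cx+d)$. The incidence conditions are $b=ac$ and $t=-ad$, and they define a smooth threefold.
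\end{proof}

\begin{definition}
A node of $\Theta_W$ is \emph{pure} if its two points both belong to $W$, or both belong to $W'$. It is \emph{mixed} otherwise. There are $n(n-1)$ pure nodes.
\end{definition}

\begin{lemma}\label{linear}
Let $W\in U$.
\begin{enumerate}
\item The $\binom n2$ nodes contained in $W$ impose independent conditions on $H^0(L)$.
\item $\Theta_W$ is the only member of $|L|$ which is singular at these nodes.
\item The pure nodes impose at least $n(n-1)-1$ conditions on $S^2H^0(L)$.
\item For $n=3$, no three pure nodes are collinear in $|L|^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the base points to vectors of $E=K_W^\perp\subset V^\vee$. Both $W$ and $W'$ are bases of $E$. The node $\{p,p'\}$ maps to $p\wedge p'$, so the pure nodes give two bases $(e_i)$ and $(e'_j)$ of $\wedge^2E$. This proves (1). Since any $n$ base points are independent, each vector in one of these two bases has all its coordinates nonzero in the other one. This implies (4).

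If (3) failed, there would be a non-trivial relation $\sum\lambda_ie_i^2=\sum\mu_j(e'_j)^2$ with some $\lambda_i=0$. The image of this symmetric tensor would contain some $e'_j$ while being spanned by a proper subset of the $e_i$, which is impossible.

For (2), let $\omega\in\wedge^2V$ be singular at the nodes contained in $W$. It vanishes on $\wedge^2E$, so for $p\in W$ the contraction $\omega(p,\cdot)$ belongs to $K_W$. Being singular at $\{p,p'\}$ forces this section of $\cH$ to be singular at the base point $p'$, hence to be zero. So $\omega(E,\cdot)=0$, that is, $\omega\in\wedge^2K_W$.
\end{proof}

\subsection{The complexes}
Let $\Phi:D^b(S)\to D^b(Z_0)$ be the integral functor whose kernel is the ideal of the universal subscheme. Addington proved that its composition with its right adjoint is $\mathrm{id}\oplus[-2]$ \cite{addington}. Hence
\begin{equation}\label{add}
\Ext^i(\Phi A,\Phi A')\simeq \Ext^i(A,A')\oplus\Ext^{i-2}(A,A'),
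\end{equation}
and on sheaves $\Phi$ induces isomorphisms on $\Hom$ and $\Ext^1$. For any $W\in X_0$ we set
$$\cF_W=\Phi(\cI_W\otimes\cH)[1].$$
By \eqref{add} these complexes are simple and have no negative self-extensions. There is no nonzero morphism between those of two distinct points of $X_0$. Moreover
\begin{equation}\label{exts}
\Ext^1(\cF_W,\cF_W)=T_WX_0,\qquad \dim\Ext^2(\cF_W,\cF_W)=2.
\end{equation}

They are the fibers of the complex $\cF_0=R\pi_*(\cI_{\Xi_n}\otimes^{\mathbf L}\cI_{\Xi_2}\otimes\cH)[1]$ on $X_0\times Z_0$, where $\Xi_k$ is the universal subscheme and $\pi$ forgets the factor $S$. This complex fits in an exact triangle
\begin{equation}\label{triangle}
\cF_0\longrightarrow\big[V\otimes\cO\to\cH^{[n]}\boxplus\cH^{[2]}\big]\longrightarrow\cT=R\pi_*(\cO_{\Xi_n}\otimes^{\mathbf L}\cO_{\Xi_2}\otimes\cH).
\end{equation}
The middle term is \eqref{eval}, placed in degrees $-1,0$. The support of $\cT$ is the locus where the two subschemes meet, which has codimension two.

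\begin{lemma}\label{local}
For $W\in U$, $\cF_W$ is locally the cokernel of a square matrix whose determinant is an equation of $\Theta_W$. At a pure node one can take a $2\times2$ matrix whose entries are local coordinates centered at the node.
\end{lemma}

\begin{proof}
The complex $\cF_W$ is the cone of $K_W\otimes\cO\to(\cI_W\otimes\cH)^{[2]}$, and $\cI_W$ has a locally free resolution of length one. So $\cF_W$ is represented by a map between bundles of the same rank. By \eqref{triangle} its determinant defines $\Theta_W$ outside a subset of codimension two, hence everywhere.

Near a node we use the coordinates of Lemma \ref{nodes}. If the node is contained in $W'$, the matrix is $\left(\begin{smallmatrix}a_1&a_2\\ b_1&b_2\end{smallmatrix}\right)$. If it is contained in $W$, then $\cF_W$ is the quotient of the direct sum of the ideals $(a_1,a_2)$ and $(b_1,b_2)$ by the two sections $a_i\oplus b_i$. It is thus generated by the classes $\epsilon_i$ of $a_i\oplus0$, with the relations $a_2\epsilon_1-a_1\epsilon_2$ and $b_2\epsilon_1-b_1\epsilon_2$.
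\end{proof}

\begin{lemma}\label{chern}
$\cF_W$ has rank zero, $\ch_1(\cF_W)=L$ and $\ch_2(\cF_W)=-\frac12L\delta$.
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{triangle}. Let $C\in|\cH|$ be smooth, of genus $n+1$, and let $S_p\subset Z_0$ be the surface of schemes containing a point $p$. Since $c_2(\cH^{[2]})=[C^{(2)}]$, we get
$$\ch_2(\cF_W)=\tfrac12L^2-[C^{(2)}]-n[S_p].$$
As $H^4(Z_0,\QQ)=S^2H^2(Z_0,\QQ)$, it is enough to pair with $\alpha^2$ for $\alpha=h_2+a\delta$. Set $u=h\cdot\cH$. The Fujiki relation, and the restrictions of $\alpha$ to $S_p$ and $C^{(2)}$, give
$$L^2\alpha^2=(2n-2)(h^2-2a^2)+2(u+2a)^2,\qquad L\delta\alpha^2=2h^2-12a^2-4au,$$
\begin{equation}\label{symC}
[S_p]\,\alpha^2=h^2-a^2,\qquad [C^{(2)}]\,\alpha^2=u^2+2au-na^2.
\end{equation}
Hence $\ch_2(\cF_W)\alpha^2=-h^2+6a^2+2au=-\frac12L\delta\alpha^2$.
\end{proof}

\section{The deformation}

\subsection{A twist}
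Let $(\cZ,\cL)\to B$ be a family of polarized fourfolds over a smooth affine variety, which is the universal deformation of $(Z_0,L)$ at a point $0\in B$. The class $\delta$ does not remain algebraic along $B$, so by Lemma \ref{chern} we need to twist $\cF_W$ by one half of it.

\begin{lemma}
After replacing $B$ by an \'etale neighbourhood of $0$, there exist a Severi-Brauer scheme $\varpi:\cP\to\cZ$, a line bundle $N$ on $\cP$, and a line bundle $\xi$ on its central fiber $P_0$, such that $N_{|P_0}=2\xi-\varpi^*\delta$.
\end{lemma}

\begin{proof}
By proper base change, we may suppose that $\delta$ mod $2$ extends to a class $\beta\in H^2(\cZ,\mu_2)$. By Gabber's theorem \cite{dejong}, the image of $\beta$ in $H^2(\cZ,\mathbb G_m)$ is the class of a Severi-Brauer scheme $\cP$. This class becomes trivial on $\cP$, so $\varpi^*\beta$ is the reduction mod $2$ of a line bundle $N$. By the Kummer sequence, $N_{|P_0}+\varpi^*\delta$ is divisible by two in $\Pic(P_0)$.
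\end{proof}

We set $\cE_W=\varpi^*\cF_W\otimes\xi$. These complexes have the same Ext groups as the $\cF_W$, and
\begin{equation}\label{hodge}
\ch_1(\cE_W)=L,\qquad \ch_2(\cE_W)=\tfrac12LN.
\end{equation}

\subsection{The moduli space}
The simple complexes without negative self-extensions on the fibers of $\cP\to B$ form a $\mathbb G_m$-gerbe over an algebraic space $\cS$, locally of finite type over $B$ \cite{lieblich}.

We use the semiregularity theorem, due to Buchweitz and Flenner \cite{bf}, and to Pridham for perfect complexes \cite{pridham}. For a perfect complex $\cE$ on $P_0$, with Atiyah class $\mathrm{at}(\cE)$, consider
$$\tau_k:\Ext^2(\cE,\cE)\longrightarrow H^{k+2}(P_0,\Omega^k),\qquad e\mapsto\mathrm{tr}(\mathrm{at}(\cE)^k\circ e).$$
The theorem states that if $\ch_{k+1}(\cE)$ remains a Hodge class along $B$, then $\tau_k$ kills all the obstructions to deforming $\cE$ over Artinian $B$-schemes.

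\begin{prop}\label{family}
There are an analytic neighbourhood $\Delta$ of $0$ in $B$ and an analytic open subset $\cX\subset\cS$, smooth and proper over $\Delta$, whose central fiber is identified with $X_0$ by $W\mapsto\cE_W$.
\end{prop}

\begin{proof}
We claim that $(\tau_0,\tau_1)$ is injective for $\cE_W$. Choose $\kappa\in H^1(T_{Z_0})$ whose contraction with $L$ is nonzero. The contraction of $\kappa$ with $\mathrm{at}(\cF_W)$ then has nonzero trace, and pulling it back shows that $\tau_0\ne0$. On the other hand, if $\bar\sigma$ generates $H^2(\cO_{Z_0})$, then $\tau_0(\bar\sigma\cdot\mathrm{id})=0$ since the rank is zero, while $\tau_1(\bar\sigma\cdot\mathrm{id})$ is a nonzero multiple of $\bar\sigma L\ne0$. The claim follows from \eqref{exts}.

By \eqref{hodge}, $\cS\to B$ is therefore smooth at each $\cE_W$. The map $X_0\to\cS_0$ is injective, and \'etale by \eqref{exts}, so it is an open immersion.

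The space $\cS$ need not be separated. However, the locus $R\subset\cS\times_B\cS$ of pairs with a nonzero morphism is closed. The diagonal is open in $R$, because a nonzero endomorphism of a simple complex is invertible, and invertibility is an open condition. Its complement in $R$ is thus closed, and it does not meet the compact set $X_0\times X_0$. So $X_0$ has a Hausdorff neighbourhood $\cX$, which is a manifold submersive over $B$. We can shrink $\cX$ so that its central fiber is $X_0$, and then so that it is proper over a neighbourhood of $0$.
\end{proof}

We will shrink $\Delta$ freely. The fibers $X_t$ of $\cX$ are hyperK\"ahler manifolds of $K3^{[n]}$-type. We denote by $\cE_x$ the complex on $P_t$ that corresponds to $x\in X_t$.

Let $k$ be the degree of $\xi$ on the fibers of $\varpi$. The restriction of $\cE_x$ to each fiber of $\varpi$ is a sum of shifts of $\cO(k)$, since this is an open condition and it holds for $t=0$. So locally on $\cX\times_\Delta\cZ$, the universal complex has the form $\varpi^*\cF\otimes\cO(k)$, for a perfect complex $\cF$ defined up to tensoring by a line bundle. We denote its fibers by $\cF_x$.

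\subsection{The duality}

\begin{prop}\label{theta}
The divisor $\Theta_0$ extends to a relative divisor in $\cX\times_\Delta\cZ$, the determinant of $\cF$. Its fiber over $t$ is given by a section of a line bundle $H_t\boxtimes L_t$, and this section defines an isomorphism $H^0(X_t,H_t)^\vee\simeq H^0(Z_t,L_t)$.
\end{prop}

\begin{proof}
The locus where $\cF$ is not of Tor-amplitude $[-1,0]$ is a closed analytic subset. By \eqref{triangle} it has codimension at least two in the central fiber, hence in the nearby fibers. On its complement $\cF$ is locally given by a square matrix. The determinants define a divisor, which extends by the Remmert-Stein theorem. It restricts to $\Theta_0$, so it contains no fiber.

The line bundle of this divisor on $X_t\times Z_t$ is an exterior product $H_t\boxtimes L_t$, with $H_t$ a deformation of $H$. For $t=0$ its equation is a tensor of rank $\binom{n+2}{2}$, so the rank is at least $\binom{n+2}2$ for small $t$. By semicontinuity, $h^0(H_t)$ and $h^0(L_t)$ are at most $\binom{n+2}2$.
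\end{proof}

Under this isomorphism $\phi_{H_t}$ becomes the map $\phi:x\mapsto\Theta_x$, where $\Theta_x\in|L_t|$ is the fiber over $x$ of our divisor.

\begin{prop}\label{periods}
The map $\psi(h_2+a\delta)=h_n+aH$ is an isometry from $L^\perp\subset H^2(Z_0,\ZZ)$ onto $H^\perp\subset H^2(X_0,\ZZ)$. Its parallel transport is a Hodge isometry for every $t\in\Delta$. In particular, the family $(X_t,H_t)$ is locally complete.
\end{prop}

\begin{proof}
The class $h_2+a\delta$ is orthogonal to $L$ exactly when $h\cdot\cH=-2a$. This is also the condition for $h_n+aH$ to be orthogonal to $H$, and both classes then have degree $h^2-2a^2$. Since $H^2(X_0,\ZZ)=H^2(S,\ZZ)\oplus\ZZ H$ as a group, the first claim follows.

Let $\cE$ be the universal complex over the gerbe. Choose a line bundle $A$ on $\cP$ with $r=\chi(\cE_W\otimes A)\ne0$, and let $\cK$ be the derived push-forward of $\cE\otimes A$ to the gerbe. The complex $\cE\otimes\cK^\vee$ has weight zero, so it descends to $\cS\times_B\cP$. On $X_0\times P_0$, its second Chern character divided by $r$ equals
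$$\ch_2(\cF_0)+(H+L)(\xi+\lambda)$$
for some $\lambda\in H^2(X_0,\QQ)$. Its K\"unneth components therefore remain Hodge classes along $\Delta$.

By \eqref{triangle}, the component of $\ch_2(\cF_0)$ in $H^2(X_0)\otimes H^2(Z_0)$ comes from $-\ch_2(\cT)=-\pi_*([\Xi_n][\Xi_2])$. It equals $-\eta$, where $\eta=\sum(f_i)_n\otimes(f_i^\vee)_2$ for dual bases $(f_i)$, $(f_i^\vee)$ of $H^2(S)$. Since $\xi=\frac12(N+\delta)$, we conclude that
$$\eta-\tfrac12H\otimes\delta-\lambda\otimes L$$
remains a Hodge class. Through $q$ this class defines a map $H^2(Z_0)\to H^2(X_0)$, whose restriction to $L^\perp$ is $\psi$. The last claim follows from the local Torelli theorem.
\end{proof}

\section{The Severi variety}

\subsection{The nodes that persist}
Fix $W\in U$, and consider a neighbourhood of $\Theta_W$ in the relative linear system $|\cL|\to\Delta$. By the Morse lemma with parameters, the local equation of a nearby divisor has a unique critical point near each node $z$ of $\Theta_W$. Its critical value is a holomorphic function $c_z$ on our neighbourhood. The divisor is smooth near $z$ if $c_z\ne0$, and has one node near $z$ if $c_z=0$. In the latter case, the differential of $c_z$ along the linear system is, up to a unit, the evaluation at this node.

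Let $\cV_W$ be defined by the vanishing of the $c_z$ for the $\binom n2$ nodes $z\subset W$.

\begin{prop}\label{porism}
The germ $\cV_W$ is smooth of relative dimension $2n$ over $\Delta$, and $\phi$ induces an isomorphism of germs $(\cX,W)\simeq\cV_W$. Moreover $\cV_W=\cV_{W'}$.
\end{prop}

\begin{proof}
By Lemma \ref{linear}(1), $\cV_W$ is smooth over $\Delta$ of relative dimension
$$\binom{n+2}{2}-1-\binom n2=2n.$$
By Lemma \ref{local}, near a pure node and for $x$ near $W$, $\cF_x$ is presented by a $2\times2$ matrix whose entries are still local coordinates. Its determinant $\Theta_x$ has a node at their common zero. Hence $\phi$ sends $(\cX,W)$ into $\cV_W\cap\cV_{W'}$.

On the central fiber, $\phi$ is the \'etale map $U\to G^\circ$ followed by the Pl\"ucker embedding. So $\phi$ is an immersion at $W$, and we conclude by comparing dimensions.
\end{proof}

\subsection{The nodes that disappear}

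\begin{prop}\label{mixed}
If $z$ is a mixed node, the germ of $c_z\circ\phi$ at $W\in\cX$ is not zero.
\end{prop}

\begin{proof}
The pairs $(W,z)$, with $z$ a mixed node of $\Theta_W$, form an \'etale cover of $G^\circ$. It is connected, because the monodromy of the base locus is the full symmetric group. By analytic continuation, the pairs for which the germ vanishes form an open and closed subset. So if the statement fails, then \emph{all} the nodes of $\Theta_W$ persist on $\Theta_x$, for all $x$ near $W$.

Suppose this is the case, and choose a local section $t\mapsto x(t)$ of $\cX$ through $W$. Blowing up the nodes of $\Theta_{x(t)}$ gives a smooth proper family of threefolds $\widehat\Theta_t$ mapping to $Z_t$. If $C$ is a smooth member of the pencil, the surface $C^{(2)}$ lies in $\Theta_W$, so its class comes from $H_4(\widehat\Theta_0)$. Its parallel transport therefore comes from $H_4(\widehat\Theta_t)$.

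The square of the symplectic form $\sigma_t$ of $Z_t$ is a holomorphic $4$-form, so it pulls back to zero on $\widehat\Theta_t$. Hence $[C^{(2)}]\,\sigma_t^2=0$. Write $\sigma_t=h_2+a\delta$ by parallel transport. Since $\sigma_t\in L^\perp$ we have $h\cdot\cH=-2a$, and \eqref{symC} gives
$$0=[C^{(2)}]\,\sigma_t^2=-na^2.$$
So all the periods lie in the hyperplane $a=0$. This is absurd, since they fill an open subset of a smooth quadric in $\PP(L^\perp\otimes\CC)$.
\end{proof}

The points $x$ near $W$ at which all the mixed nodes are smoothed thus form a non-empty open set. We choose a very general $t$ in its projection to $\Delta$, and we now write $(X,H)$ and $(Z,L)$ for the fibers over $t$. By Proposition \ref{periods} both manifolds have Picard rank one. Since $q(H)>0$, $X$ is projective by Huybrechts' criterion, and $H$ is ample because it is effective.

\begin{coro}\label{generic}
The map $\phi_H$ is generically finite. There is a dense Zariski open subset $X^\circ\subset X$ such that, for $x\in X^\circ$:
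\begin{enumerate}
\item the singular locus $\Sigma_x$ of $\Theta_x$ consists of $n(n-1)$ nodes;
\item $\cF_x$ is locally the cokernel of a square matrix with determinant $\Theta_x$, of corank two at each node;
\item $\Sigma_x$ imposes exactly $\binom n2$ conditions on $H^0(L)$, and at least $n(n-1)-1$ on $S^2H^0(L)$;
\item $\Theta_x$ is the only member of $|L|$ singular along $\Sigma_x$, and for $n=3$ no three points of $\Sigma_x$ are collinear.
\end{enumerate}
Moreover, $Y$ is the closure of a generically reduced component of $\Sev_{n(n-1)}(Z,L)$.
\end{coro}

\begin{proof}
The conditions are constructible, so it suffices to check them at the points near $W$ where the mixed nodes are smoothed. There, (1) and (2) follow from Lemma \ref{nodes} and the proof of Proposition \ref{porism}. The lower bounds in (3), and (4), follow from Lemma \ref{linear} by semicontinuity.

The Zariski tangent space of the Severi variety at $\Theta_x$ is the quotient of $H^0(\cI_{\Sigma_x}\otimes L)$ by the equation of $\Theta_x$. By the lower bound, it has dimension at most $2n$. But the Severi variety contains the $2n$-dimensional germ $\phi(X,x)$. So it is smooth of dimension $2n$ at $\Theta_x$, and $\Sigma_x$ imposes exactly $\binom n2$ conditions.
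\end{proof}

\subsection{The small resolutions}
The analytic local class group of a threefold node is isomorphic to $\ZZ$. Its two generators are the ideals of the planes of the two rulings, and they correspond to the two local small resolutions. We choose a generator at each node $z$ of a nodal divisor $\Theta\in|L|$. A Weil divisor $D$ on $\Theta$ then has local invariants $m_z(D)\in\ZZ$, and it is Cartier if and only if they all vanish.

If none of them vanishes, $\mathrm{Proj}\bigoplus_{j\ge0}\cO(jD)$ is a projective small resolution, determined by the signs of the $m_z(D)$. Every projective small resolution arises in this way, from the image of an ample divisor. The following residue relation is classical, see \cite{schoen}.

\begin{lemma}\label{residue}
There exist nonzero linear forms $\rho_z$ on the fibers of $2L$ at the nodes such that, for any Weil divisor $D$ on $\Theta$ and any $s\in H^0(Z,2L)$,
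$$\sum_z m_z(D)\,\rho_z(s(z))=0.$$
\end{lemma}

\begin{proof}
The link of $z$ is $S^2\times S^3$, and its third homology group is identified with the local class group. Let $\ell_z$ be the chosen generator. Removing from $D$ small neighbourhoods of the nodes shows that $\sum m_z(D)\ell_z=0$ in the homology of the smooth locus of $\Theta$. The same relation then holds in $H_4(Z\smallsetminus\Theta)$ between the tubes $T_z$ over the $\ell_z$.

Let $\theta$ be the equation of $\Theta$ and $\sigma$ the symplectic form. We integrate the closed form $s\sigma^2/\theta^2$ over this relation. Near $z$, choose coordinates in which $\theta=y_1^2+\dots+y_4^2$, and write the form as $f(y)\,dy/\theta^2$. By the Gysin sequence, $T_z$ generates the fourth homology of the complement of the cone. The integral of $f(y)\,dy/\theta^2$ over the cycle $S^1\times S^3\to\CC^4$, $(w,v)\mapsto\varepsilon wv$, where $S^3\subset\mathbb R^4$, is a nonzero constant times $f(0)$. So the same is true for $T_z$.
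\end{proof}

Let $x\in X^\circ$. By Corollary \ref{generic}(2), $\cF_x$ is invertible on the smooth locus of $\Theta_x$. At a node it is presented by a $2\times2$ matrix whose entries must be local coordinates, so it is a generator of the local class group. Hence $\cE_x$ is a rank one reflexive sheaf on $\varpi^{-1}(\Theta_x)$. As $N$ has degree $2k$ on the fibers of $\varpi$, we can write
$$(\cE_x^{\otimes2})^{\vee\vee}\otimes N^{-1}=\varpi^*\cD_x$$
for a rank one reflexive sheaf $\cD_x$ on $\Theta_x$, all of whose local invariants are $\pm2$. We denote by $\widetilde\Theta_x\to\Theta_x$ the associated projective small resolution. It varies holomorphically with $x$.

\begin{prop}\label{two}
For $x\in X^\circ$ the set $\Sigma_x$ is self-associated, and $\Theta_x$ has exactly two projective small resolutions. The point $x\in X^\circ$ is determined by $\Theta_x$ and the resolution $\widetilde\Theta_x$.
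\end{prop}

\begin{proof}
Applied to $\cD_x$, Lemma \ref{residue} gives a linear relation between the evaluations of quadrics at the nodes, with no zero coefficient. Together with Corollary \ref{generic}(3), this means that $\Sigma_x$ is self-associated. By the same Corollary the relation is unique up to scalar. So the vector of local invariants of any Weil divisor is proportional to that of $\cD_x$. The only projective small resolutions are therefore those of $\cD_x$ and $\cD_x^\vee$.

Suppose that $x,x'\in X^\circ$ give the same divisor $\Theta$ and the same resolution. Then $\cF_x$ and $\cF_{x'}$ have the same class at every node, so $\cE_{x'}\simeq\cE_x\otimes\varpi^*M$ for a line bundle $M$ on $\Theta$. By the Grothendieck-Lefschetz theorem, $M$ extends to $Z$. Since $\cE_x$ and $\cE_{x'}$ have the same Chern character, $L\cdot c_1(M)=0$, and $M$ is trivial by the hard Lefschetz theorem. So $\cE_x\simeq\cE_{x'}$, which means that $x=x'$.
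\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For our pair $(X,Z)$, the two isomorphisms are given by Propositions \ref{theta} and \ref{periods}. Assertions (1) and (2) follow from Corollary \ref{generic} and Proposition \ref{two}.

Since $\phi_H$ is generically finite, its general fiber lies in $X^\circ$. By Proposition \ref{two}, this fiber injects into the set of the two projective small resolutions. By Proposition \ref{porism}, disjoint neighbourhoods of $W$ and $W'$ in $\cX$ have the same image, so the degree of $\phi_H$ is at least two. This proves (3).

Finally, both families over $\Delta$ are locally complete and $t$ is very general. So $(X,H)$ and $(Z,L)$ are generic points, over $\overline\QQ$, of their irreducible moduli spaces. We spread out these varieties, the divisor of Proposition \ref{theta}, the complex that induces $\psi$ and the family of resolutions, over a variety that dominates $\cM_n^\gamma$ and $\cN_n^\gamma$. On a dense open subset of this variety, the degree of $\phi_H$, the rank conditions of Corollary \ref{generic} and the signs of the resolutions are unchanged. The theorem thus holds for general members.
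\end{proof}

\section{The sixfold}

\subsection{The Coble quartic}
We now let $n=3$, so that $Z\subset\PP^9$ is the singular scheme of the quartic $(g=0)$. By a six-secant conic we mean a smooth conic together with six distinct points lying on it and on $Z$. Note that $Z$ contains no conic: when $\Pic(Z)=\ZZ L$, the degree of any curve is a multiple of $q(L)=4$, since $L$ has divisibility one.

\begin{proof}[Proof of Theorem \ref{sixfold}]
Let $(\Gamma,\Sigma)$ be a six-secant conic. The partial derivatives of $g$ restrict to sections of a line bundle of degree six on $\Gamma\simeq\PP^1$. They vanish on $\Sigma$, and they are not all zero. Hence
$$dg_{|\Gamma}=f\cdot\theta_\Gamma,$$
where $f$ is an equation of $\Sigma$ in $\Gamma$ and $\theta_\Gamma$ is a nonzero linear form on $\PP^9$. So the polar map contracts $\Gamma$ to the point $[\theta_\Gamma]$.

Differentiating along $\Gamma$ at $z\in\Sigma$ shows that $\theta_\Gamma$ lies in the image of the Hessian of $g$ at $z$. Since $dg$ vanishes on $Z$, the kernel of this Hessian contains the affine tangent space of $Z$. By symmetry $\theta_\Gamma$ vanishes on that tangent space. In other words, the hyperplane section defined by $\theta_\Gamma$ is singular along $\Sigma$.

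For a general $\Theta\in Y$, the six nodes span a plane, are self-associated, and no three of them are collinear. They therefore lie on a unique conic $\Gamma$, which is smooth. By Corollary \ref{generic}(4), $\theta_\Gamma$ is an equation of $\Theta$.

Conversely, a six-secant conic near $\Gamma$ gives a hyperplane section near $\Theta$ with six singular points. This section belongs to the Severi variety, which coincides with $Y$ near $\Theta$, and the conic is recovered from its nodes. The two constructions are thus inverse to each other.
\end{proof}

\begin{remark}
On the Hilbert scheme, the base locus $W\sqcup W'$ consists of the vertices of two triangles inscribed in a conic, and the six pure nodes are their sides. That these are self-associated is the classical theorem that the six sides are tangent to a second conic.
\end{remark}

\subsection{Lagrangian bundles}
Consider on a projective space a vector bundle with a symplectic form with values in a line bundle $M$, and two Lagrangian subbundles $A_1,A_2$. Let $D_j$ be the locus where $\dim(A_1\cap A_2)\ge j$. Locally, the $D_j$ are the corank loci of a symmetric matrix. We call them \emph{transverse} if this matrix is transverse to the rank stratification. A general EPW sextic is such a locus $D_1$.

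\begin{prop}\label{noEPW}
For $n\ge3$, the variety $Y$ of Theorem \ref{main} is not a transverse Lagrangian degeneracy locus. For $n$ odd, it is not a subcanonical variety with canonical singularities either.
\end{prop}

\begin{proof}
By Theorem \ref{main}, $Y$ is birational to the quotient of $X$ by its antisymplectic involution, which for very general $X$ is the only non-trivial birational automorphism \cite[section 4]{debarre}. This quotient has canonical singularities and torsion canonical class. So $Y$ has Kodaira dimension zero. For $n$ odd it has geometric genus zero, since $\sigma^n$ is anti-invariant. A subcanonical variety with canonical singularities and Kodaira dimension zero has trivial canonical bundle, so the second claim follows.

Suppose that $Y=D_j$ is transverse. Its codimension is $\binom{j+1}2=\binom n2$, so $j=n-1$, and $D_{n+1}$ is empty for dimension reasons. Along $D_n$ the transverse singularity of $Y$ is $\CC^n/\pm1$, which is canonical. On the smooth locus, with $A=A_1\cap A_2$, the normal bundle is $S^2A^\vee\otimes M$ and we have an exact sequence
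$$0\longrightarrow A\longrightarrow A_1\longrightarrow A_2^\vee\otimes M\longrightarrow A^\vee\otimes M\longrightarrow0.$$
Hence $jc_1(M)-2c_1(A)=eh$ for some integer $e$, where $h$ is the hyperplane class. By adjunction,
$$2K_Y=\big(ne-(n+1)(n+2)\big)h.$$
Kodaira dimension zero forces $ne=(n+1)(n+2)$, so $n$ divides $2$.
\end{proof}

By Lemma \ref{residue}, a nodal hyperplane section of $Z$ can fail to be factorial only if its nodes impose dependent conditions on $|2L|$. Theorem \ref{main} provides a $2n$-dimensional family of such sections. For $Z$ very general, does every non-factorial member of $|L|$ belong to $Y$?

\end{document}
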